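\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\title{Smoothness of correlations in the Anderson model\\ at arbitrary disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{defini}{Definition}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{prob}{Problem}

\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Ff}{{\mathcal F}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\CM}{{\mathbb C}}
\newcommand{\EM}{{\mathbb E}}
\newcommand{\HM}{{\mathbb H}}
\newcommand{\PM}{{\mathbb P}}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\AU}{{\underline{A}}}
\newcommand{\EU}{{\underline{E}}}
\newcommand{\zU}{{\underline{z}}}
\newcommand{\sigU}{{\underline{\sigma}}}
\newcommand{\rr}{{\mathsf r}}
\newcommand{\im}{\mathop{\rm Im}}
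\newcommand{\re}{\mathop{\rm Re}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\fin}{\hfill$\Box$\vspace{.2cm}}

\begin{document}

\maketitle

\begin{abstract}
We prove that all correlation functions of the Anderson model on $\ZM^d$ are
infinitely differentiable at pairwise distinct energies, in every dimension
and at every strength of the disorder. The single-site distribution may be
Gaussian, or belong to a large class of smooth distributions with unbounded
support. Nothing is assumed about the nature of the spectrum. In particular,
the current-current correlation measure has a smooth density on the whole
complement of the diagonal, and the Kubo--Greenwood conductivity is a smooth
function of the Fermi energy and of the nonzero frequency, also across any
mobility edge. The underlying estimate is that averaged products of retarded
and advanced Green functions at different energies decay faster than any
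power of the distance, uniformly up to the real axis.
\end{abstract}

\tableofcontents

\vspace{.5cm}

\noindent KEY WORDS: {\em Anderson model, current-current correlations, ac-conductivity}

\section{Correlation Functions}
\label{sec-intro}

\noindent The transport coefficients of a disordered solid are averages of
products of several resolvents. This paper concerns the regularity of such
averages as functions of the energies. We work with the Anderson Hamiltonian
on $\ell^2(\ZM^d)$,
\begin{equation}
\label{eq-model}
H\psi(x)\;=\;\lambda\sum_{y\sim x}\psi(y)+V_x\,\psi(x)\,,
\end{equation}
where $y\sim x$ means that $x$ and $y$ are nearest neighbors, and the $V_x$
are independent random variables with a common density $g$. The hopping
amplitude $\lambda\neq0$ is arbitrary. Small $|\lambda|$ means strong
disorder, and large $|\lambda|$ weak disorder.

To observables $A_1,\dots,A_N$ one associates the $N$-point correlation
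function
\begin{equation}
\label{eq-KN}
K_N(E_1,\dots,E_N)\;=\;\EM\,\langle0|\delta(H-E_1)A_1\cdots\delta(H-E_N)A_N|0\rangle\,.
\end{equation}
To begin with, this is only a distribution. For $N=1$ and $A_1=1$ it is the
density of states (DOS). For $N=2$, with components of the velocity as
observables, it is the {\em current-current correlation measure}, which
determines the linear response to an electric field. We show that $K_N$ is a
smooth function wherever the energies are pairwise distinct.

The case $N=1$ has a long history. Constantinescu, Fr\"ohlich and Spencer
\cite{CFS} obtained analyticity of the DOS at strong disorder or high energy
from a random walk expansion. Bovier, Campanino, Klein and Perez \cite{BCKP}
treated strong disorder by supersymmetry, and Kaminaga, Krishna and Nakamura
\cite{KKN} allowed locally analytic densities. Dolai, Krishna and Mallick
\cite{DKM} proved smoothness in the localized regime. Dolai \cite{Do} proved it
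at all disorders when $g$ is a convolution with a Cauchy density.

Much less is known for $N\geq2$. The closest earlier work is that of Bellissard
and Hislop \cite{BH}. For $g$ analytic in a strip, and at strong disorder, they
proved that $K_N$ is analytic in a region of the form
$|E_j-E_k|>a_0|\lambda|$. They named the existence of a smooth density for the
current-current correlation measure as one of the main problems of the subject.
Klein, Lenoble and M\"uller \cite{KLM} formulated their Mott-type bound in terms
of a conductivity {\em measure}, because no density was known; see also
\cite{KM,CGH}. We know of no published result giving a density for frequencies
$|E_1-E_2|$ small compared with the band width, even under a localization
assumption.

There are two obstacles. First, retarded and advanced Green functions are
analytic in opposite half-planes of the potential, so that no shift of contours
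regularizes both. One has to distinguish the two energies through the densities
$|\psi|^2$ of the corresponding solutions. This difficulty also appears in the
decorrelation estimates of Klopp \cite{Kl}, which for $d\geq2$ are restricted to
distant energies. Second, the Green function itself cannot be assumed to decay.
Extended states have recently been shown to exist for $d\geq3$ and weak uniform
disorder \cite{OA1}, and they are expected for the distributions considered here.

Our method is to take the Fourier transform with respect to the potential. The
variable $\ell_x$ dual to $V_x$ is the time that the particle spends at $x$. The
average of a retarded factor times an advanced factor becomes a scalar product,
in which both factors have the same $\ell$. The proof then has three steps.
\begin{enumerate}
\item Where $\ell$ is large, it has the form $\sum_j|\phi_j|^2$, with just one
approximate solution $\phi_j$ for each Green function. This holds in a fixed
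cube, whatever happens outside the cube.
\item With very high probability, a bounded number of solutions at different
energies cannot have matching densities. So only small values of $\ell$
contribute to the scalar product.
\item A cutoff on $\ell$ absorbs the particle wherever it is trapped for a long
time. Rare potential barriers provide traps at every disorder, and this
suppresses propagation over long distances.
\end{enumerate}

Several ingredients are borrowed. The Gaussian integral used in the first step
is the bosonic half of the supersymmetric formalism \cite{BCKP}, and the reading
of $|\phi|^2$ as an occupation time goes back to random walk representations
such as \cite{BFS}. The comparison of densities at two energies is Klopp's idea
\cite{Kl}. Nets of Cauchy data were used for unique continuation by Ding and
Smart \cite{DS}. Compressing a shift to an interval is the device of Lax and
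Phillips \cite{LP}. Rare resonant cells also serve as absorbers, by a different
mechanism, in the proof of two-dimensional localization \cite{OA2}. No theorem
from these papers is used below.

\subsection{Contents of the Paper}

Section~\ref{sec-main} contains the hypotheses and the results.
Section~\ref{sec-sep} separates the densities of solutions at different
energies. In Section~\ref{sec-fourier} we pass to the Fourier representation and
show that long occupation times do not contribute. Section~\ref{sec-trunc}
derives from this a bound valid at all distances, and Section~\ref{sec-traps}
proves decay at large distances. The theorems are deduced in
Section~\ref{sec-proof}.

\section{The Model, Hypotheses, and the Main Results}
\label{sec-main}

\noindent Let $\gamma_s$ be the centered Gaussian density of variance $s^2$. We
assume that there are $\alpha>0$ and, for all small $s>0$, probability densities
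$g_s$ with the following properties.
\begin{enumerate}
\item[(H1)] Smoothness: $\|g-g_s*\gamma_s\|_{L^1}\leq\exp(-s^{-\alpha})$.
\item[(H2)] Bounds: the densities $g_s$, and each of their absolute moments, are
bounded uniformly in $s$. Moreover $\liminf_{s\to0}\inf_I g_s>0$ for every
compact interval $I$.
\end{enumerate}

\begin{lemma}
\label{lem-examples}
These hypotheses hold in each of the following cases.

\noindent (a) $g$ is the convolution of a nondegenerate Gaussian with any
probability measure whose moments are finite.

\noindent (b) $g=e^{-W}$, where $W$ is holomorphic and polynomially bounded in a
strip about the real axis, is real on $\RM$, and satisfies $W(v)\geq c|v|^a-C$
there for some $a,c>0$.
\end{lemma}

\pf In case (a), lower the variance of the Gaussian by $s^2$. In case (b), choose
$k\geq1$ with $|W'(z)|\leq C(1+|z|)^k$ in a smaller strip, and put
$S=s^{-1/(4k)}$. Let $f$ equal $g$ on the rectangle $|\re z|\leq S$,
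$|\im z|\leq\sqrt s$, and vanish elsewhere. On the rectangle,
$f(v+iw)=g(v)(1+O(s^{1/4}))$. Let $Z,Z'$ be independent standard Gaussian
variables. Then $\tilde g(v)=\EM f(v+isZ')$ is real, lies between $g/2$ and $2g$
on $[-S,S]$, and vanishes elsewhere. Also
$\tilde g*\gamma_s(v)=\EM f(v+s(Z+iZ'))$. The event $|Z+iZ'|\leq s^{-1/2}$ has
probability $1-e^{-1/(2s)}$. By the mean value property it contributes
$(1-e^{-1/(2s)})g(v)$ when $|v|\leq S-1$. Hence
$$\|g-\tilde g*\gamma_s\|_{L^1}\leq3e^{-1/(2s)}+3\int_{|v|\geq S-2}g(v)\,dv\,.$$
Normalizing $\tilde g$ gives $g_s$. \fin

Thus $g$ may be a Gaussian, a multiple of $1/\cosh v$ or of $e^{-v^4}$, or any
compactly supported law with an arbitrarily small Gaussian component added.

We take the observables $\AU=(A_1,\dots,A_N)$ to be nonrandom, translation
invariant and of finite range. The identity and the velocities $i[H,X_\mu]$,
where $X_\mu$ is a position operator, are examples. Write
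$z_j=E_j+i\sigma_j\eta_j$ with $\sigma_j=\pm$ and $\eta_j>0$. The $N$-point Green
function is
\begin{equation}
\label{eq-GA}
G_\AU(\zU)\;=\;\EM\,\langle0|(H-z_1)^{-1}A_1\cdots(H-z_N)^{-1}A_N|0\rangle\,.
\end{equation}

\begin{theo}
\label{th-smooth}
Let $d\geq1$, $\lambda\neq0$ and $N\geq1$, and assume (H1) and (H2). For every
choice of signs $\sigU$, the boundary value
$G^\sigU_\AU(\EU)=\lim_{\eta_1,\dots,\eta_N\downarrow0}G_\AU(\zU)$ exists and is
infinitely differentiable on
$$\{\EU\in\RM^N\,;\;E_j\neq E_k\ \mbox{ whenever }\ \sigma_j\neq\sigma_k\}\,.$$
On this set the convergence is locally uniform, together with all derivatives.
\end{theo}

Theorem~\ref{th-smooth} follows from a statement about spatial decay. Let
$G(x,y;z)=\langle x|(H-z)^{-1}|y\rangle$, let $|x|$ be the maximum norm, and put
$$\Gamma(\zU)\;=\;\EM\prod_{j=1}^NG(x_j,y_j;z_j)\,,\qquad\qquad
\rr\;=\;\max_j|x_j-y_j|\,.$$
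For $0<\kappa<1$, we call $\zU$ {\em $\kappa$-separated} if $|E_j|\leq1/\kappa$
for all $j$, and $|E_j-E_k|\geq\kappa$ whenever $\sigma_j\neq\sigma_k$.

\begin{theo}
\label{th-decay}
Under the same assumptions, for all $\kappa$ and $M$ there is $C<\infty$ such that
$$|\Gamma(\zU)|\;\leq\;C\,(1+\rr)^{-M}$$
for all sites $x_j,y_j$ and all $\kappa$-separated $\zU$ with
$0<\eta_j\leq|\lambda|$.
\end{theo}

The current-current correlation measure $m_{\mu\mu'}$ is the finite measure on
$\RM^2$ given by (\ref{eq-KN}) with $A_1=i[H,X_\mu]$ and $A_2=i[H,X_{\mu'}]$. At
zero temperature and Fermi energy $E_F$, the Kubo--Greenwood conductivity measure
on the positive frequencies is the image of
$\pi(E_1-E_2)^{-1}1_{\{E_2\leq E_F<E_1\}}\,m_{11}$ under the map
$(E_1,E_2)\mapsto E_1-E_2$; compare \cite{KLM,KM}.

\begin{coro}
\label{cor-main}
Under the same assumptions, $K_N$ is a $C^\infty$ function on the set where the
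energies are pairwise distinct. In particular, $m_{\mu\mu'}$ has a $C^\infty$
density $m_{\mu\mu'}(E_1,E_2)$ on $\{E_1\neq E_2\}$. The conductivity measure has
on $(0,\infty)$ the density
$$\sigma_{\rm ac}(E_F,\nu)\;=\;\frac\pi\nu\int_{E_F-\nu}^{E_F}m_{11}(E+\nu,E)\,dE\,,$$
and $\sigma_{\rm ac}$ is $C^\infty$ on $\RM\times(0,\infty)$.
\end{coro}

So a metal-insulator transition leaves no singularity of finite order in the
conductivity at any nonzero frequency. The coincident planes cannot be added to
the domain in Theorem~\ref{th-smooth}. Indeed, for $A_1=A_2=1$ the resolvent
identity shows that $G_\AU^{+-}$ has a pole on the diagonal wherever the DOS is
positive.

Our conclusion is smoothness, whereas \cite{BH} obtains analyticity in its
smaller region. We do not treat bounded potentials, and our constants are not
controlled as $\kappa\to0$. The following question is therefore not answered here.

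\begin{prob}
In a region of extended states, determine the behavior of $m_{11}(E_1,E_2)$ as
$E_1-E_2\to0$. \hfill$\Box$
\end{prob}

We close this section with conventions and standard tools. Dividing $H$ by
$\lambda$ preserves the hypotheses, so from now on $\lambda=1$ and $H=\Delta+V$,
with $\Delta$ the adjacency matrix. We write $B_r(x)=\{y\,;\,|y-x|\leq r\}$. The
set $B^\circ$ consists of the sites of $B$ all of whose neighbors are in $B$. The
Green function of the restriction of $H$ to $\Lambda$ is $G_\Lambda$, extended by
zero. The dot product is always bilinear. Positive constants $c,C$ may depend on
$d,g,N,\kappa$ and on the exponents and the cube size $b$ that have been fixed.
They never depend on the sites, the energies, or the parameters $t$ and
$\epsilon$ introduced below.

The Combes--Thomas estimate \cite[Chapter~10]{AW} states that, for any real
potential, any $\Lambda\subset\ZM^d$ and $0<\eta=|\im z|\leq2$,
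\begin{equation}
\label{eq-CT}
|G_\Lambda(x,y;z)|\;\leq\;2\eta^{-1}e^{-c\eta|x-y|}\,.
\end{equation}
The Remez inequality of Brudnyi and Ganzburg \cite{BG} states that, for a real
polynomial $P$ of degree at most $k$, a cube $Q\subset\RM^n$ and a subset
$Q'\subset Q$ of positive measure,
\begin{equation}
\label{eq-remez}
\sup_Q|P|\;\leq\;\left(4n\,|Q|/|Q'|\right)^k\,\sup_{Q'}|P|\,.
\end{equation}
Finally, for finite $B\subset\Lambda$, the Schur complement formula reads
\begin{equation}
\label{eq-schur}
G_\Lambda(x,y)=G_{\Lambda\setminus B}(x,y)+u_x\cdot S_B^{-1}u_y\,,\qquad
S_B=1_B(\Delta+V-z)1_B-\Sigma_B\,,
\end{equation}
where $\Sigma_B=1_B\Delta G_{\Lambda\setminus B}\Delta1_B$ and
$u_x=1_B(1-\Delta G_{\Lambda\setminus B})\delta_x$. Neither $\Sigma_B$ nor $u_x$
depends on the potential in $B$. The matrix $\Sigma_B$ is symmetric, its rows and
columns indexed by $B^\circ$ vanish, and $\im\Sigma_B\geq0$ when $\im z>0$.

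\section{Separation of the Densities of Solutions}
\label{sec-sep}

\noindent Fix signs and real energies as in the definition of
$\kappa$-separation. For a family $\phi=(\phi_1,\dots,\phi_N)$ of
$\RM^2$-valued functions, put
$$\varrho(x)=\sum_j|\phi_j(x)|^2\,,\qquad\qquad Q(x)=\sum_j\sigma_j|\phi_j(x)|^2\,.$$

\begin{defini}
\label{def-deg}
Let $B=B_b(x)$. A real potential $U$ is {\em $\epsilon$-degenerate} in $B$ if
$\max_B|U|>1/\epsilon$, or if there is a family $\phi$ on $B$ such that
$$|(\Delta+U-E_j)\phi_j|\leq\epsilon\ \mbox{ on $B^\circ$ for all $j$},\qquad
|Q|\leq\epsilon\ \mbox{ and }\ \varrho\leq1\ \mbox{ on }B,\qquad\varrho(x)\geq1/8\,.$$
\end{defini}

This property is stable. For $\epsilon\leq1/2$,
\begin{equation}
\label{eq-stable}
U\mbox{ is $\epsilon$-degenerate and }\max_B|U'-U|\leq\epsilon
\quad\Longrightarrow\quad U'\mbox{ is $2\epsilon$-degenerate.}
\end{equation}

\begin{proposi}
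\label{prop-sep}
For every $M$ there is $b=b(M,N,d)$ with the following property. If the $U_x$ are
independent, with bounded densities and finite moments of all orders, then
$$\PM\{U\mbox{ is $\epsilon$-degenerate in }B_b(0)\}\;\leq\;C\epsilon^M\,,
\qquad0<\epsilon<1\,.$$
The constant depends on the laws only through bounds on their densities and
moments.
\end{proposi}

Let $e$ be the first unit vector, and call $x\cdot e$ the {\em height} of $x$.
The eigenvalue equations can be solved upwards by the recursion
\begin{equation}
\label{eq-rec}
\phi_j(x+e)\;=\;(E_j-U_x)\phi_j(x)-\sum_{y\sim x,\;y\neq x+e}\phi_j(y)\,.
\end{equation}
Put $D_x=\{y\,;\,|y-x|<N,\ y\cdot e\geq x\cdot e\}$.

\begin{lemma}
\label{lem-poly}
Fix the values of $\phi$ at heights $x\cdot e-1$ and $x\cdot e$, and continue
$\phi$ by (\ref{eq-rec}). Then $Q(x+Ne)$ is a polynomial of degree at most $2N$
in the variables $U_y$, $y\in D_x$. Its supremum in absolute value over
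$[-1,1]^{D_x}$ is at least $c\,\varrho(x)$.
\end{lemma}

\pf The first assertion is clear from (\ref{eq-rec}). Set $U_y=v$ at all heights
above that of $x$. The variable $U_x$ enters the recursion only once, in
$\phi_j(x+e)$. So $\phi_j(x+Ne)$ is affine in $U_x$, with slope
$\phi_j(x)\,\tau(v-E_j)$, where $\tau$ is a fixed polynomial of degree exactly
$N-1$. The coefficient of $U_x^2$ in $Q(x+Ne)$ is thus
$$\sum_j\sigma_j\,a_j\,\tau(v-E_j)^2\,,\qquad\qquad a_j=|\phi_j(x)|^2\,.$$
Suppose that this vanishes for all $v$. The translates of a polynomial span all
polynomials of the same or lower degree. Hence the measure
$\sum_j\sigma_ja_j\delta_{E_j}$ annihilates the polynomials of degree at most
$2N-2$. As it has at most $N$ atoms, it is zero. Energies of opposite signs are
distinct, so all $a_j$ vanish. The lower bound now follows by homogeneity, since
the set of $(a,\EU)$ with $a_j\geq0$, $\sum a_j=1$ and $\EU$ $\kappa$-separated
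is compact. \fin

\noindent{\bf Proof of Proposition~\ref{prop-sep}: } We choose $b$ large, then
$\beta>0$ small depending on $b$, and we may assume that $\epsilon$ is small
depending on both. By the moment bounds, $\max|U|\leq\epsilon^{-\beta}$ on
$B_b(0)$ outside an event of probability $C\epsilon^M$. Assume this inequality,
and let $\phi$ be as in Definition~\ref{def-deg}. All cubes below are centered at
$0$.

\vspace{.1cm}
\noindent 1. We first find a shell that carries few large values of $\phi$. For
$0\leq k\leq2d+2$, put
$$\epsilon_k=\epsilon^{4^{-k}}\,,\qquad b_k=\lfloor2^{-k}b\rfloor\,,\qquad
Y_k=\{x\in B_{b_k}\,;\,\varrho(x)\geq\epsilon_k^2\}\,.$$
Each $Y_k$ contains $0$ and has at most $(2b+1)^d$ points. For large $b$ there is
therefore $k\leq2d+1$ with $|Y_{k+1}|\geq b^{-1/2}|Y_k|$. Consider the shells
$Z=B_{b'}\setminus B_{b'-2}$ with $b_{k+1}+N+2\leq b'\leq b_k$. There are at
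least $2^{-k-2}b$ of them, and a site lies in at most two. So one of them
satisfies
\begin{equation}
\label{eq-shell}
n_0\,:=\,|Y_k\cap Z|\;\leq\;2^{2d+4}\,b^{-1/2}\,|Y_{k+1}|\,.
\end{equation}

\vspace{.1cm}
\noindent 2. We replace $\phi$ by a function with discrete data. On $Y_k\cap Z$,
let $f$ be the rounding of $\phi$ to the grid $\epsilon_k\ZM^{2N}$. On the rest of
$Z$, let $f=0$. Define $\tilde\phi$ on $B_{b'}$ by $\tilde\phi=f$ on $Z$, and by
(\ref{eq-rec}) whenever $x+e\in B_{b'-2}$. This is a well-defined recursion in
the height. The errors in the data and in the equations are $O(\epsilon_k)$, and
each step multiplies them by at most $C\epsilon^{-\beta}$. For small $\beta$ we
get $|\tilde\phi-\phi|\leq\epsilon_k^{3/4}$ on $B_{b'}$. In particular
$f\neq0$, so $n_0\geq1$.

Let $\tilde\varrho$ and $\tilde Q$ be formed from $\tilde\phi$. Then
$|\tilde Q|\leq4\epsilon_k^{3/4}$ on $B_{b'}$, and
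$\tilde\varrho\geq\frac12\epsilon_k^{1/2}$ on $Y_{k+1}$. For each $x\in Y_{k+1}$
we thus have
\begin{equation}
\label{eq-event}
\tilde\varrho(x)>0\,,\qquad|\tilde Q(x+Ne)|\leq8\epsilon_k^{1/4}\,\tilde\varrho(x)\,,
\qquad\max_{D_x}|U|\leq\epsilon^{-\beta}\,.
\end{equation}
Let $Y$ be a largest part of $Y_{k+1}$ contained in one residue class modulo
$2N\ZM^d$. By (\ref{eq-shell}), $|Y|\geq c_1b^{1/2}n_0$, with $c_1>0$ depending
only on $N$ and $d$.

\vspace{.1cm}
\noindent 3. Now regard $k$, $b'$, $Y_k\cap Z$, $f$ and $Y$ as fixed. Given $U$ at
heights below $x\cdot e$, the function $\tilde\phi$ is known at heights up to
$x\cdot e$. The event (\ref{eq-event}) then depends only on $U$ in $D_x$. By
Lemma~\ref{lem-poly} and (\ref{eq-remez}), its conditional probability is at most
$$C\epsilon^{-\beta|D_x|}\,\epsilon_k^{1/(8N)}\;\leq\;\epsilon_k^{1/(10N)}\,.$$
The sets $D_x$, $x\in Y$, are disjoint, and their ranges of heights are equal or
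disjoint. By successive conditioning, (\ref{eq-event}) holds for all $x\in Y$
with probability at most $\epsilon_k^{|Y|/(10N)}$.

The number of choices of $k$, $b'$, $Y_k\cap Z$ and $Y$ depends only on $b$ and
$d$. For each choice there are at most $(C/\epsilon_k)^{2Nn_0}$ functions $f$.
The total probability is therefore at most a constant times the largest of the
numbers
$$\epsilon_k^{\,n_0\left(c_1b^{1/2}/(10N)-2N\right)}\,,\qquad k\leq2d+1\,,\quad n_0\geq1\,.$$
For $b$ large in terms of $M$, $N$ and $d$, these are at most $\epsilon^M$. \fin

\section{Fourier Representation in the Potential}
\label{sec-fourier}

\noindent In Sections~\ref{sec-fourier}--\ref{sec-traps}, $t$ is a large
parameter, $\zU$ is $\kappa$-separated, and $1/t\leq\eta_j\leq2$. A quantity is
{\em negligible} if it is $O(t^{-M})$ for every $M$, uniformly in $\zU$ and in
the sites. By (\ref{eq-CT}), $\Gamma$ is negligible when $\rr>t^2$, so we assume
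$\rr\leq t^2$. Let $\Lambda$ be the union of the cubes $B_{t^3}(x_j)$. By
(\ref{eq-CT}) and the resolvent identity, replacing $G$ by $G_\Lambda$ changes
$\Gamma$ negligibly.

Fix an integer $b\geq1$ and a number $\epsilon$, and define $s$, $L$, $R$, as
follows:
\begin{equation}
\label{eq-param}
t^{-1/6}\leq\epsilon\leq(\log t)^{-p}\,,\qquad s=\epsilon^2\,,\qquad
L=\epsilon^{-6}\,,\qquad R=b\lceil2\log_2t\rceil\,,
\end{equation}
where $p=\max(1,1/\alpha)$. By (H1), replacing $g$ by $g_s*\gamma_s$ changes the
average by at most $t^N|\Lambda|e^{-s^{-\alpha}}$, which is negligible. Let the
$U_x$ be independent with density $g_s$, and put
$$\theta=\gamma_s^{1/2}\,,\qquad\Phi_U(V)=\prod_{x\in\Lambda}\theta(V_x-U_x)\,,\qquad
F_\pm(V)=\prod_{j:\,\sigma_j=\pm}G_\Lambda(x_j,y_j;E_j+i\eta_j)\,.$$
Since $H$ is real, we obtain, with the scalar product of $L^2(\RM^\Lambda,dV)$,
\begin{equation}
\label{eq-overlap}
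\Gamma\;=\;\EM\,\langle F_-\Phi_U,\,F_+\Phi_U\rangle+\mbox{negligible}\,.
\end{equation}
We use the unitary Fourier transform with kernel proportional to
$e^{i\ell\cdot V}$. Multiplication by $e^{-iuV_x}$ then increases $\ell_x$ by
$u$, and $\hat\theta(\ell)$ is a positive multiple of $e^{-s^2\ell^2}$. For
$X\subset\Lambda$, let $P_X$ be the orthogonal projection onto the functions
whose Fourier transform is supported in $\{\ell_x\leq L\mbox{ for all }x\in X\}$.

\begin{defini}
Given $U$, a site $x$ is {\em regular} if $B_b(x)\subset\Lambda$ and $U$ is not
$\epsilon$-degenerate in $B_b(x)$. It is {\em protected} if all sites of $B_R(x)$
are regular.
\end{defini}

\begin{proposi}
\label{prop-confine}
Uniformly in $U$ and in the choice of a set $X$ of protected sites, the quantity
$\langle F_-\Phi_U,(1-P_X)F_+\Phi_U\rangle$ is negligible.
\end{proposi}

The proof rests on a description of the Fourier transforms of $F_\pm\Phi_U$ in a
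cube $B=B_b(x)$. For $\ell\in\RM^\Lambda$, put $\bar\ell=\max_B|\ell|$. Call
$\ell$ {\em $\pm$-realizable} in $B$ if there are functions $\phi_j:B\to\RM^2$,
indexed by the $j$ with $\sigma_j=\pm$, such that
\begin{equation}
\label{eq-real}
\Big|\ell-\sum_j|\phi_j|^2\Big|\leq\epsilon\,\bar\ell\ \mbox{ on }B\,,\qquad\quad
|(\Delta+U-E_j)\phi_j|\leq\epsilon\,\bar\ell^{\,1/2}\ \mbox{ on }B^\circ\,.
\end{equation}

\begin{lemma}
\label{lem-support}
Let $B=B_b(x)\subset\Lambda$ and $\max_B|U|\leq1/\epsilon$. Let $\Ff_\pm$ be the
set of $\ell$ with $L\leq\bar\ell\leq t^2$ that are not $\pm$-realizable in $B$.
Then
$$\big\|1_{\Ff_\pm}\widehat{F_\pm\Phi_U}\big\|\;\leq\;t^Ce^{-c/\epsilon^2}\,.$$
\end{lemma}

\pf We treat $F_+$, so that $j$ runs over the indices with $\sigma_j=+$. Freeze
the potential outside $B$. The relevant values of $\ell\in\RM^B$ fill a volume at
most $t^C$, and the factors of $\Phi_U$ outside $B$ are normalized. By
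Plancherel's theorem, it suffices to bound by $t^Ce^{-c/\epsilon^2}$, at each
such $\ell$, the Fourier transform of $F_+\prod_{y\in B}\theta(V_y-U_y)$ in the
variables of $B$.

\vspace{.1cm}
\noindent 1. Let $S_j(V)$ be the matrix $S_B$ of (\ref{eq-schur}) at the energy
$z_j$. The norms of $\Sigma_B$ and $u_{x_j},u_{y_j}$ are at most $Ct$. By
Cramer's rule, $F_+\prod_j\det S_j$ is a polynomial in the potential on $B$, of
bounded degree and with coefficients at most $t^C$. As $S_j$ is symmetric with
negative definite imaginary part,
$$\frac{\pi^{|B|}}{\det(iS_j)}\;=\;\int_{(\RM^2)^B}e^{-i\phi_j\cdot S_j\phi_j}\,d\phi_j\,.$$
With $\varrho=\sum_j|\phi_j|^2\in\RM^B$, we have
$\sum_j\phi_j\cdot S_j(V)\phi_j=\sum_j\phi_j\cdot S_j(U)\phi_j+\varrho\cdot(V-U)$.
The integral over $V$ is thus Gaussian. Up to the factor $e^{i\ell\cdot U}$, the
Fourier transform equals
\begin{equation}
\label{eq-integral}
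\int q(\ell-\varrho)\,\exp\Big\{-s^2(\ell-\varrho)\cdot(\ell-\varrho)
-i\sum_j\phi_j\cdot S_j(U)\phi_j\Big\}\,d\phi\,,
\end{equation}
where $q$ is a polynomial of bounded degree with coefficients at most $t^C$.

\vspace{.1cm}
\noindent 2. The integrand is an entire function of the coordinates of $\phi$.
Define a linear map $\xi=D\phi$ by $\xi_j=1_{B^\circ}(\Delta+U-E_j)\phi_j$. We
deform the contour to
$$\phi'=\phi-i\tau D\phi\,,\qquad\qquad\tau=c_0/(s^2\bar\ell)\,,$$
with a small constant $c_0$. Since $\|D\|\leq C/\epsilon$ and
$s^2L=\epsilon^{-2}$, we have $\tau\|D\|\leq C\epsilon$.

The deformation does not affect the term containing $\Sigma_B$, because $\xi$ is
supported in $B^\circ$. The term containing $\eta_j$ remains a damping, because
$\re(\phi_j'\cdot\phi_j')\geq0$. The remaining part of $S_j(U)$ is real. Hence
$$\Big|\exp\Big\{-i\sum_j\phi_j'\cdot S_j(U)\phi_j'\Big\}\Big|\;\leq\;e^{-2\tau\|\xi\|^2}\,.$$
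The continuation of $\varrho(y)$ is
$\varrho'(y)=\varrho(y)-\tau^2|\xi(y)|^2-2i\tau\,\phi(y)\cdot\xi(y)$. Using
$(u+v)^2\geq u^2/2-v^2$ and $\tau\|\xi\|\leq\|\phi\|$, we get
$$\re\,(\ell-\varrho')\cdot(\ell-\varrho')\;\geq\;
\tfrac12\|\ell-\varrho\|^2-5\tau^2\|\phi\|^2\|\xi\|^2\,.$$
If $\|\ell-\varrho\|\leq\bar\ell$, then $\|\phi\|^2\leq C\bar\ell$, and
$5s^2\tau^2\|\phi\|^2\leq\tau$ for small $c_0$. If $\|\ell-\varrho\|>\bar\ell$,
then $\|\phi\|^2\leq C\|\ell-\varrho\|$, and
$5\tau^2\|\phi\|^2\|\xi\|^2\leq C\epsilon^2\|\ell-\varrho\|^2$. In both cases the
deformed integrand is bounded by
\begin{equation}
\label{eq-deformed}
t^C\,(1+\|\ell-\varrho\|)^C\,\exp\Big\{-\tau\|\xi\|^2-\tfrac14s^2\|\ell-\varrho\|^2\Big\}\,.
\end{equation}
The same bound holds with $\tau$ replaced by any number in $[0,\tau]$. This gives
uniform decay at infinity and justifies the deformation. Its Jacobian is bounded.

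\vspace{.1cm}
\noindent 3. As $\ell$ is not realizable, every $\phi$ violates one of the two
conditions (\ref{eq-real}). So either
$s^2\|\ell-\varrho\|^2\geq s^2\epsilon^2L^2=\epsilon^{-6}$, or
$\tau\|\xi\|^2\geq c_0\epsilon^2/s^2=c_0\epsilon^{-2}$. The exponent in
(\ref{eq-deformed}) is therefore at most
$-c\epsilon^{-2}-\frac18s^2\|\ell-\varrho\|^2$. Integration over $\phi$ costs one
more factor $t^C$. \fin

\noindent{\bf Proof of Proposition~\ref{prop-confine}: } The functions $F_\pm$ are
holomorphic and bounded by $(2t)^N$ for $\im V_x\leq1/(2t)$. Shifting $V_x$ by
$i\beta$ multiplies the Fourier transform by $e^{\beta\ell_x}$, and
$|\theta(v+i\beta)|=e^{\beta^2/(4s^2)}\theta(v)$. Taking $\beta=1/(2t)$ and
$\beta=-s$, we see that $\widehat{F_\pm\Phi_U}$ has negligible norm on
$\{\ell_x>t^2\}$ and on $\{\ell_x<-L\}$. We may thus restrict the scalar product
to $\ell\in[-L,t^2]^\Lambda$.

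Suppose that $\ell_x>L$ for some $x\in X$. As long as the cube of radius $b$ about
the current site contains a site where $\ell$ is more than twice as large, move
to that site. This stops after at most $2\log_2t$ steps, hence at a regular site
$x'$. In $B=B_b(x')$ we then have $L<\ell_{x'}\leq\bar\ell\leq2\ell_{x'}$.

If $\ell$ were both $+$- and $-$-realizable in $B$, the two families together,
divided by $2\bar\ell^{\,1/2}$, would satisfy the conditions of
Definition~\ref{def-deg}. This contradicts the regularity of $x'$. So $\ell$
belongs to $\Ff_+$ or to $\Ff_-$ for the cube $B$. The domain of integration is
thus covered by at most $2|\Lambda|$ sets. On each of them one factor has
negligible norm, by Lemma~\ref{lem-support}, and the other has norm at most $t^N$.
\fin

\section{Estimates on Truncated Green Functions}
\label{sec-trunc}

\noindent Define $\vartheta$ by $\hat\vartheta=1_{[-L,L]}\hat\theta$, and put
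$\Psi_U(V)=\prod_{x\in\Lambda}\vartheta(V_x-U_x)$. The function $\vartheta$ is
real and $\|\Psi_U\|\leq1$. Since $sL=\epsilon^{-4}$, both $\|\Psi_U-\Phi_U\|$ and
$\sup|\vartheta-\theta|$ are negligible. In particular,
\begin{equation}
\label{eq-theta}
\vartheta\geq\tfrac12\theta(0)\ \mbox{ on }[-s,s]\,,\qquad\qquad
\int_{-s}^s\vartheta^2\;\geq\;c\,.
\end{equation}
By (\ref{eq-overlap}) and Proposition~\ref{prop-confine}, for any random set $X$
of protected sites,
\begin{equation}
\label{eq-basic}
|\Gamma|\;\leq\;\EM\big[\,\|P_XF_+\Psi_U\|\;\|P_XF_-\Psi_U\|\,\big]+\mbox{negligible}\,.
\end{equation}
From here on, only Green functions with $\im z>0$ occur.

Let $\HM$ be the algebra of bounded continuous functions on
$\{V\in\CM^\Lambda\,;\,\im V_x\leq0\mbox{ for all }x\}$ that are holomorphic in
the interior. It contains $G_{\Lambda'}(x,y;z)$ for $\Lambda'\subset\Lambda$ and
$\im z>0$. Let $\Hh_L\subset L^2(\RM^\Lambda)$ consist of the functions whose
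Fourier transform is supported in $[-L,\infty)^\Lambda$. It contains $\Psi_U$.
For $f\in\HM$, let $|f|_X$ be the norm of the operator $\Psi\mapsto P_X(f\Psi)$
on $\Hh_L$.

\begin{lemma}
\label{lem-algebra}
(i) The seminorm $|\cdot|_X$ is submultiplicative, $|f|_X\leq\sup|f|$, and
$\|P_Xf\Psi\|\leq|f|_X\|P_X\Psi\|$ for $\Psi\in\Hh_L$.

\noindent (ii) If $x,y\in X\cap\Lambda'$ and $\im z>0$, then
$|G_{\Lambda'}(x,y;z)|_X\leq4L$.

\noindent Both statements remain true when some variables outside $X$ are frozen
at real values and $L^2$ is taken in the remaining ones.
\end{lemma}

\pf By the Paley--Wiener theorem in the variable $V_x$, multiplication by
$f\in\HM$ preserves each subspace defined by a support condition $\ell_x\geq l$.
Hence it preserves $\Hh_L$, and $P_Xf=P_XfP_X$. This gives (i).

For (ii), apply (\ref{eq-schur}) in $\Lambda'$ with $B=\{x,y\}$:
$$G_{\Lambda'}(x,y)\;=\;i\int_0^\infty e^{-iuS_B}(x,y)\,du\,.$$
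The integrand has modulus at most $1$. Adding a constant $v$ to the potential on
$B$ multiplies it by $e^{-iuv}$. So, as a multiplication operator, it increases
$\sum_{x'\in B}\ell_{x'}$ by exactly $u$. This sum is at least $-|B|L$ on $\Hh_L$,
and at most $|B|L$ on the range of $P_X$. Only $u\leq4L$ can therefore
contribute. Frozen variables play no role in either argument. \fin

\begin{proposi}
\label{prop-near}
For every $0<\delta<1$, one has $|\Gamma|\leq Ct^\delta$.
\end{proposi}

\pf Take $\epsilon=t^{-\delta/(6N)}$, choose $M$ with
$\epsilon^M\leq t^{-N-1}$, and let $b$ be given by Proposition~\ref{prop-sep}. The
sites $x_j,y_j$ are all protected outside an event of probability
$CR^d\epsilon^M\leq Ct^{-N}$. On that event take $X=\emptyset$, and bound the
integrand in (\ref{eq-basic}) by $t^N$. Otherwise, let $X$ consist of these sites.
Lemma~\ref{lem-algebra} then bounds the integrand by $(4L)^N=4^Nt^\delta$. \fin

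\section{Absorption by Traps}
\label{sec-traps}

\begin{proposi}
\label{prop-far}
For every $0<\delta<1$, the quantity $\Gamma$ is negligible when
$\rr\geq t^\delta$.
\end{proposi}

In this section $M=3d+2$, the integer $b$ is given by
Proposition~\ref{prop-sep}, and $\epsilon=(\log t)^{-p}$. Thus $L$ is a power of
$\log t$, and $R\leq C/\epsilon$. After relabeling and, if needed, taking complex
conjugates, we may assume that $|x_1-y_1|\geq t^\delta$ and $\sigma_1=+$. Write
$$a=x_1\,,\qquad z=z_1=E+i\eta\,,\qquad\psi(x)=G_\Lambda(x,a;z)\,.$$
We may also assume $\eta\leq L^{-2}$, since otherwise (\ref{eq-CT}) suffices.

Introduce further independent variables $\zeta_x\in\{0,1\}$ with
$\PM\{\zeta_x=1\}=\epsilon^M$. We call $(U_x,\zeta_x)$ the {\em label} of $x$. Let
$X$ be the set of protected sites with $\zeta_x=0$, and put
$$\Xi(x)\;=\;P_X\big(\psi(x)\Psi_U\big)\;\in\;L^2(\RM^\Lambda)\,.$$
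By (\ref{eq-basic}) and Lemma~\ref{lem-algebra}(i), it is enough to show that
$\EM\|\Xi(y_1)\|^2$ is negligible.

The equation for $\psi$ shows that $V_x\psi(x)$ is bounded. So the Fourier
transform of $\psi(x)\Psi_U$ is an $H^1$ function of $\ell_x$, with values in
$L^2$ of the other variables. For $x\in X$, let $\Aa(x)$ be the norm of its value
at $\ell_x=L$, after applying $P_{X\setminus\{x\}}$. For $x\notin X$, let
$\Aa(x)=0$. Since $V_x$ acts as $-i\partial/\partial\ell_x$, in both cases
\begin{equation}
\label{eq-loss}
\im\,\big\langle\Xi(x),\,P_X(V_x\psi(x)\Psi_U)\big\rangle\;=\;-\tfrac12\Aa(x)^2\,.
\end{equation}
Thus $\Aa(x)^2$ measures the absorption at $x$ caused by the cutoff. We shall
show that, on average, it controls $\|\Xi(x)\|^2$.

For a site $y$, put $r=\lceil\log_2L\rceil$, $T=B_r(y)$ and
$T'=T\setminus\{y\}$. Let $J=[E+8d,E+8d+1]$. When the potential on $T'$ is
$v\in J^{T'}$, the Neumann series gives
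\begin{equation}
\label{eq-barrier}
\|G_{T'}(z')\|\leq1/(6d)\,,\qquad|G_{T'}(x,x';z')|\leq4^{-|x-x'|}
\qquad\mbox{for }\re z'=E\,.
\end{equation}
So $T'$ is a barrier around $y$. It forms a trap at energy $E$ when the potential
at $y$ is close to the real number
$$w_0(v)\;=\;E+\sum_{x,x'\sim y}G_{T'}(x,x';E)\;\in\;[E-1,E+1]\,.$$
Let $U^v$ be the potential equal to $v$ on $T'$, to $w_0(v)$ at $y$, and to $U$
elsewhere. Let $\Gg_y$ be the set of $v\in J^{T'}$ such that $U^v$ is not
$2\epsilon$-degenerate in any cube $B_b(x)$ with $x\in B_R(y)$. This set depends
only on $U$ outside $T$.

\begin{defini}
A site $y$ is {\em open} if $B_{2R}(y)\subset X$ and $\Gg_y$ has Lebesgue measure
at least $1/2$. An edge is open if both its endpoints are. Let $\Theta(x)$ be the
least number of open edges on a path from $a$ to $x$ in $\ZM^d$.
\end{defini}

Whether $y$ is open depends only on the labels in $B_{4R}(y)$.

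\begin{lemma}
\label{lem-perc}
Let $n=\lfloor t^\delta/(20R)\rfloor$. Then
$\PM\{\Theta(y_1)<n/2\}\leq e^{-n}$.
\end{lemma}

\pf Let $|y-a|\leq t$, so that $B_{4R}(y)\subset\Lambda$. By
Proposition~\ref{prop-sep}, the inclusion $B_{2R}(y)\subset X$ fails with
probability at most $CR^d\epsilon^M$. Next, choose $v$ uniformly in $J^{T'}$, and
replace the value of $U^v$ at $y$ by an independent uniform variable in
$[E-2,E+2]$. This variable falls within $\epsilon$ of $w_0(v)$ with probability
$\epsilon/2$. If it does and $v\notin\Gg_y$, then by (\ref{eq-stable}) the new
potential is $4\epsilon$-degenerate in one of the cubes. The new potential has
independent values, so Proposition~\ref{prop-sep} applies to it. Hence
$\EM|J^{T'}\setminus\Gg_y|\leq CR^d\epsilon^{M-1}$. By Markov's inequality,
$$\PM\{y\mbox{ is not open}\}\;\leq\;CR^d\epsilon^{M-1}\,.$$

Given a path from $a$ to $y_1$, put $a_0=a$. Let $a_{k+1}$ be the vertex that
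follows the last visit of the path to $B_{10R}(a_k)$. This defines
$a_1,\dots,a_n$, at mutual distances greater than $10R$, with
$|a_{k+1}-a_k|=10R+1$. There are at most $(CR^d)^n$ such sequences. If the path
has fewer than $n/2$ open edges, then at least $n/2$ of the $a_k$ are within
distance $1$ of a site that is not open. For a fixed sequence these events are
independent. The probability in question is thus at most
$$(CR^d)^n\,2^n\,(CR^d\epsilon^{M-1})^{n/2}\;\leq\;(C\epsilon^{1/2})^n\;\leq\;e^{-n}\,.$$
\fin

\begin{lemma}
\label{lem-observe}
Fix the labels outside $T=B_r(y)$, and let $\EM_T$ be the average over the labels
in $T$. For any values of the labels in $T$ that make $y$ open,
$$\|\Xi(y)\|^2\;\leq\;C_t\;\EM_T\big[\Aa(y)^2\big]\,,\qquad\qquad
C_t=\exp\big(C(\log\log t)^{d+1}\big)\,.$$
\end{lemma}

\pf Let $X^*=X\setminus T$ for the given labels. It contains
$B_{2R}(y)\setminus T$. Changing the labels in $T$ does not affect $X$ outside
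$B_{2R}(y)$. Therefore
\begin{equation}
\label{eq-mono}
X\setminus T\subset X^*\qquad\mbox{for every choice of the labels in }T\,.
\end{equation}
For a function $f$ of the potential outside $T$, write $|f|_*=|f|_{X^*}$ and
$$\|f\|_*\;=\;\Big\|P_{X^*}\Big(f\prod_{x\in\Lambda\setminus T}\vartheta(V_x-U_x)\Big)\Big\|\,,$$
both taken in $L^2(\RM^{\Lambda\setminus T})$. We have
$|T|\leq C(\log\log t)^d$. Hence any factor of the form
$(C|T|/\epsilon)^{C|T|}$ is at most $C_t$, and we let the constant in $C_t$ change
from line to line.

\vspace{.1cm}
\noindent 1. By (\ref{eq-schur}) and Cramer's rule,
$$\psi(y)=\frac{\Nn}{\det S_T}\,,\qquad\qquad\Nn=\sum_{I\subset T'}c_I\prod_{x\in I}V_x\,,$$
where the $c_I\in\HM$ depend only on the potential outside $T$. Since
$S_T^{-1}=1_TG_\Lambda1_T$, this can be written as
$$\psi(y)\;=\;\det\big[(V_x-i)G_\Lambda(x,x')\big]_{x,x'\in T}\;
\sum_Ic_I\,\frac{\prod_{x\in I}V_x}{\prod_{x\in T}(V_x-i)}\,.$$
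The last fractions belong to $\HM$ and are bounded by $1$. The entries of the
determinant equal
$\delta_{xx'}+(z-i)G_\Lambda(x,x')-\sum_{x''\sim x}G_\Lambda(x'',x')$. As
$B_{r+1}(y)\subset X$, Lemma~\ref{lem-algebra} bounds their seminorms by $CL$.
Consequently $\|\Xi(y)\|\leq C_t\max_I\|c_I\|_*$.

\vspace{.1cm}
\noindent 2. Let $\Nn(v)$ be the value of $\Nn$ when the potential on $T'$ is
frozen at $v\in J^{T'}$. Interpolation at the corners of this cube gives
$\|c_I\|_*\leq C^{|T|}\sup_v\|\Nn(v)\|_*$. On a subset of $\Gg_y$ of measure at
least $1/4$, we have $\|\Nn(v)\|_*^2\leq4\int_{\Gg_y}\|\Nn\|_*^2$. Apply
(\ref{eq-remez}), with this subset, to the real linear functionals of the
vector-valued polynomial $\Nn(v)$. The result is
\begin{equation}
\label{eq-step2}
\|\Xi(y)\|^2\;\leq\;C_t\int_{\Gg_y}\|\Nn(v)\|_*^2\,dv\,.
\end{equation}

\vspace{.1cm}
\noindent 3. Let $G'=G_{\Lambda\setminus\{y\}}$. Formula (\ref{eq-schur}) with
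$B=\{y\}$ gives
$$\psi(y)=\frac{\chi}{V_y-w}\,,\qquad w=z+\sum_{x,x'\sim y}G'(x,x')\,,\qquad
\chi=\delta_{ya}-\sum_{x\sim y}G'(x,a)\,.$$
If $S'$ is the submatrix of $S_T$ indexed by $T'$, then
$\det S_T=(V_y-w)\det S'$, so that $\Nn=\chi\det S'$. With $v$ frozen, the entries
of $S'$ have seminorms at most $CL$, by Lemma~\ref{lem-algebra}. Hence
\begin{equation}
\label{eq-step3}
\|\Nn(v)\|_*\;\leq\;C_t\,\|\chi(v)\|_*\,.
\end{equation}
The resolvent identity also gives
$$1_{T'}G'1_{T'}\;=\;G_{T'}+G_{T'}\,\Delta\,1_{\Lambda\setminus T}\,G'\,1_{\Lambda\setminus T}\,\Delta\,G_{T'}\,.$$
The entries of $G'$ on the right are taken at sites of $X^*$. So
(\ref{eq-barrier}) and Lemma~\ref{lem-algebra}(ii) yield
\begin{equation}
\label{eq-w}
|w-w_0(v)|_*\;\leq\;C\eta+Cr^{2d}\,16^{-r}L\;\leq\;CL^{-2}\,.
\end{equation}

\vspace{.1cm}
\noindent 4. We have $(V_y-w)^{-1}=i\int_0^\infty e^{-iu(V_y-w)}du$. Thus the
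Fourier transform of $\psi(y)\vartheta(V_y-U_y)$ in $V_y$, evaluated at
$\ell_y=L$, equals $i\chi\,h(w)$, where
$$h(w)\;=\;\int_{-L}^Le^{i(L-\ell)w+i\ell U_y}\,\hat\theta(\ell)\,d\ell\,.$$
Put $h_0=\int\hat\theta=\sqrt{2\pi}\,\theta(0)$, which is large. If
$|U_y-w_0(v)|\leq s$, then $|h(w_0(v))|\geq h_0/2$ by (\ref{eq-theta}). Expanding
the exponential and using (\ref{eq-w}), we find
$$|h(w)-h(w_0(v))|_*\;\leq\;h_0\big(e^{2L|w-w_0(v)|_*}-1\big)\;\leq\;h_0/4\,.$$
It follows that
\begin{equation}
\label{eq-step4}
\|h(w)\chi(v)\|_*\;\geq\;\|\chi(v)\|_*\qquad\mbox{if }\ |U_y-w_0(v)|\leq s\,.
\end{equation}

\vspace{.1cm}
\noindent 5. Now change the labels in $T$, taking $\zeta_y=0$ and $\zeta=1$ on
$T'$. This choice of $\zeta$ has probability at least $\epsilon^{M|T|}$, and it
makes $X\cap T'$ empty. By Plancherel's theorem in the variables of $T'$, and by
(\ref{eq-mono}),
$$\Aa(y)^2\;\geq\;1_{\{y\in X\}}\int_{\Gg_y}\|h(w)\chi(v)\|_*^2\,
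\prod_{x\in T'}\vartheta(v_x-U_x)^2\,dv\,.$$
Average this over $U$ on $T$, keeping only the pairs $(U,v)$ with
$\max_T|U-U^v|\leq s$. For such pairs $y\in X$, by (\ref{eq-stable}) and the
definition of $\Gg_y$, and (\ref{eq-step4}) applies. By (H2), the density $g_s$ is
bounded below at all the values concerned. With (\ref{eq-theta}), we obtain
$$\EM_T\big[\Aa(y)^2\big]\;\geq\;s\,(c\,\epsilon^M)^{|T|}\int_{\Gg_y}\|\chi(v)\|_*^2\,dv\,.$$
Together with (\ref{eq-step2}) and (\ref{eq-step3}), this proves the lemma. \fin

\noindent{\bf Proof of Proposition~\ref{prop-far}: } Put $\mu=1/(8dC_t)$ and
$W(x)=e^{\mu\Theta(x)}$. Multiply the equation $(H-z)\psi=\delta_a$ on $\Lambda$
by $\Psi_U$, and apply $P_X$. Take the scalar product with $W(x)\Xi(x)$, sum over
$x$, and keep the imaginary part. By (\ref{eq-loss}), and since $W(a)=1$ and
$\|\Xi(a)\|\leq t$,
$$\sum_xW(x)\Big(\tfrac12\Aa(x)^2+\eta\|\Xi(x)\|^2\Big)\;\leq\;
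t+\sum_{\{x,x'\}}|W(x)-W(x')|\,\|\Xi(x)\|\,\|\Xi(x')\|\,,$$
where the last sum runs over the edges of $\Lambda$. The function $\Theta$ is
constant across an edge that is not open, and it changes by at most $1$ across an
open one. The last sum is therefore at most
$$2d\mu\sum_{y\ {\rm open}}W(y)\,\|\Xi(y)\|^2\,.$$

Changing the labels in $B_r(y)$ affects openness only inside $B_{5R}(y)$. It thus
changes $\Theta(y)$ by at most $CR$. Since $\mu R\to0$, it changes $W(y)$ by a
factor at most $2$. Lemma~\ref{lem-observe} now gives
$$\EM\big[1_{\{y\ {\rm open}\}}W(y)\|\Xi(y)\|^2\big]\;\leq\;
2C_t\,\EM\big[W(y)\Aa(y)^2\big]\,.$$
As $4d\mu C_t=1/2$, the terms containing $\Aa$ absorb the sum over the edges after
averaging. We are left with $\EM[W(y_1)\|\Xi(y_1)\|^2]\leq t/\eta\leq t^2$. By
Lemma~\ref{lem-perc},
$$\EM\|\Xi(y_1)\|^2\;\leq\;t^2e^{-\mu n/2}+t^2e^{-n}\,.$$
This is negligible, because $\mu n=t^{\delta-o(1)}$. \fin

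\section{Proof of Theorems~\ref{th-smooth} and \ref{th-decay}}
\label{sec-proof}

\noindent Propositions~\ref{prop-near} and \ref{prop-far} hold for every $N$, and
they allow energies of the same sign to coincide. They therefore apply to
derivatives as well. This is what lets us reach the real axis.

\vspace{.2cm}
\noindent{\bf Proof of Theorem~\ref{th-decay}: } For $0\leq u\leq1/2$, let $f(u)$
be the value of $\Gamma$ when each $z_j$ is replaced by $z_j+i\sigma_ju$. Recall
that $\partial_zG(x,y;z)=\sum_{x'}G(x,x';z)G(x',y;z)$. So $f^{(k)}(u)$ is a finite
linear combination of sums, over $k$ intermediate sites, of averaged products of
$N+k$ Green functions with $\kappa$-separated energies. We claim that, with
$t=1/u$ and for every $M$,
\begin{equation}
\label{eq-deriv}
|f^{(k)}(u)|\leq Ct\,,\qquad\qquad\mbox{and}\qquad\qquad
|f^{(k)}(u)|\leq Ct^{-M}\ \mbox{ if }\ \rr\geq t\,.
\end{equation}
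For bounded $t$ this follows from (\ref{eq-CT}), so let $t$ be large. Take
$\delta=1/(dk+2)$, and sort the terms by the largest distance between the two
arguments of one Green function.

The terms in which this distance exceeds $t^2$ have a negligible sum, by
(\ref{eq-CT}). There are at most $t^C$ terms in which it lies in
$[t^\delta,t^2]$, and each is negligible by Proposition~\ref{prop-far}. There are
at most $Ct^{\delta dk}$ remaining terms, each bounded by $Ct^\delta$ according to
Proposition~\ref{prop-near}. If $\rr\geq t$, there are none, since
$(k+1)t^\delta<t$. This proves (\ref{eq-deriv}).

Let $M\geq1$ be an integer and $u_0=1/\max(\rr,2)$. Taylor's formula gives
$$f(0)\;=\;\sum_{k=0}^M\frac{(-u_0)^k}{k!}f^{(k)}(u_0)
+\frac{(-1)^{M+1}}{M!}\int_0^{u_0}u^Mf^{(M+1)}(u)\,du\,.$$
By (\ref{eq-deriv}), every term is bounded by $Cu_0^M$. \fin

\noindent{\bf Proof of Theorem~\ref{th-smooth}: } With $x_1=x_{N+1}=0$, we have
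$$G_\AU(\zU)\;=\;\sum\;\prod_{j=1}^N\langle y_j|A_j|x_{j+1}\rangle\;\;
\EM\prod_{j=1}^NG(x_j,y_j;z_j)\,,$$
where the sum runs over the remaining sites. The number of nonzero terms with
$\rr\leq n$ grows polynomially in $n$. By Theorem~\ref{th-decay}, $G_\AU$ is thus
bounded on the set of $\kappa$-separated $\zU$ with $0<\eta_j\leq1$. Every
derivative of $G_\AU$ is a multiple of a function of the same kind, with repeated
energies and with additional observables equal to $1$. So all derivatives are
bounded there too.

Let $\EU$ be in the domain of the theorem, and choose a small cube about it. On
the product of this cube with $\{0<\eta_j\leq1\}$, which is convex, $G_\AU$ and
each of its derivatives are uniformly Lipschitz. They extend continuously to
$\eta_1=\dots=\eta_N=0$, and the theorem follows. \fin

\noindent{\bf Proof of Corollary~\ref{cor-main}: } For $f\in C_c^\infty(\RM)$, the
operator
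$$\frac1{2\pi i}\int f(E)\big[(H-E-i\eta)^{-1}-(H-E+i\eta)^{-1}\big]\,dE$$
converges in norm to $f(H)$ as $\eta\downarrow0$. Test (\ref{eq-KN}) against
products of such functions with disjoint supports, and use
Theorem~\ref{th-smooth}. This gives
$$K_N\;=\;(2\pi i)^{-N}\sum_\sigU\sigma_1\cdots\sigma_N\;G_\AU^\sigU$$
on the set of pairwise distinct energies. The formula for $\sigma_{\rm ac}$ is a
change of variables. Its integrand is evaluated on a compact subset of
$\{E_1\neq E_2\}$, so $\sigma_{\rm ac}$ is smooth. \fin

\end{document}
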